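\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\PB}{PB}
\DeclareMathOperator{\vol}{vol}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Q}{\mathbb{Q}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\title[Volumes of mapping tori and normal generation]{Volumes of mapping tori and normal generation in mapping class groups and braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a closed orientable 3-manifold is triangulated with $t$ tetrahedra, then the monodromy of any fiber of genus $g>16t$ normally generates $\Mod(S_g)$. This settles a conjecture of Baik--Kin--Shin--Wu on fibered cones, first asked as a question by Margalit. We also prove that the least volume of a pseudo-Anosov mapping torus with monodromy in a proper normal subgroup of $\Mod(S_g)$ grows like $g$, whereas it stays bounded for the whole group. For normal subgroups of the braid group $\B_n$ with non-abelian quotient, the least volume grows like $n$.
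\end{abstract}

\maketitle

\section{Introduction}

Write $S_{g,n}$ for the connected orientable surface with genus $g$ and $n$ punctures, and $S_g$ for $S_{g,0}$. We denote the mapping class group of a surface $S$ by $\Mod(S)$, and the subgroup fixing every puncture by $\PMod(S)$. An element $f$ \textit{normally generates} $\Mod(S)$ if it lies in no proper normal subgroup. The \textit{mapping torus} of $f$ is
$$M_f=S\times[0,1]\,/\,(x,1)\sim(f(x),0).$$
By a theorem of Thurston, $M_f$ is hyperbolic exactly when $f$ is pseudo-Anosov. If $b_1(M_f)\geq 2$, then $M_f$ fibers in infinitely many ways. Its fibrations correspond to the primitive integral classes in finitely many open cones of $H^1(M_f;\mathbb{R})$, the \textit{fibered cones} \cite{Thu86}.

Elements of proper normal subgroups tend to be complicated. For the Torelli group $\I_g$, Farb--Leininger--Margalit \cite{FLM08} bounded the dilatations $\lambda(f)$ away from 1 uniformly in $g$. Baik--Shin \cite{BS20} proved that the least asymptotic translation length of $\I_g$ on the curve graph has order $1/g$ rather than $1/g^2$. Lanier--Margalit \cite{LM22} showed that every pseudo-Anosov $f\in\Mod(S_g)$ with $\lambda(f)<\sqrt2$ is a normal generator. See \cite{BK25} for a survey. Following a question of Margalit, Baik--Kin--Shin--Wu proposed the following.

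\begin{conj}[{\cite[Conjecture 1.3]{BKSW23}}]\label{conj}
In a fibered cone of a closed hyperbolic 3-manifold, the monodromies of all but finitely many primitive integral classes normally generate the mapping class groups of their fibers.
\end{conj}

They proved this for the classes in any 2-dimensional rational subspace, and hence when $b_1=2$. Over a compact subset of the open fibered face, it follows from \cite{LM22} and the continuity of normalized entropy \cite{Fri82}. That argument breaks down near the boundary of the face, where normalized entropy is unbounded. Our first theorem gives the full conjecture with an explicit bound.

\begin{thm}\label{thm:cone}
Let $M$ be a closed orientable 3-manifold triangulated with $t$ tetrahedra. If $M=M_f$ with $f\in\Mod(S_g)$ and $g>16t$, then $f$ normally generates $\Mod(S_g)$. In particular, Conjecture \ref{conj} is true.
\end{thm}

The proof is not affected by Dehn filling, so the number of tetrahedra can be replaced by the volume. For a subgroup $H$ of a mapping class group, set
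$$V(H)=\inf\{\vol(M_f)\mid f\in H \text{ is pseudo-Anosov}\}.$$
We write $A\asymp B$ when $A/B$ lies between two universal positive constants.

\begin{thm}\label{thm:volume}
For $g\geq3$, as $H$ ranges over the proper normal subgroups of $\Mod(S_g)$,
$$\inf_H V(H)\asymp g.$$
\end{thm}

\noindent
By contrast, $V(\Mod(S_g))$ is bounded independently of $g$, by Penner's examples \cite{Pen91} and the inequality \eqref{eq:KM} below. For the Torelli group and the level $m$ subgroups, the lower bound was known, because volume controls the rank of homology (see \cite{ALM16}). However, some proper normal subgroups lie in no level $m$ subgroup \cite{CMM21}. Together with \eqref{eq:KM}, Theorem \ref{thm:volume} recovers the theorem of Lanier--Margalit with a worse constant. It also gives the analogous theorem for the Weil--Petersson metric (Corollary \ref{cor:WP}).

The braid group $\B_n$ is the mapping class group of the $n$-punctured disk $D_n$ relative to its boundary. It has infinite abelianization, so here one asks whether a normal subgroup contains $[\B_n,\B_n]$.

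\begin{thm}\label{thm:braid}
For $n\geq4$, as $H$ ranges over the normal subgroups of $\B_n$ that do not contain $[\B_n,\B_n]$,
$$\inf_H V(H)\asymp n.$$
\end{thm}

The argument of Baik--Shin \cite{BS20} plays the transition matrix of $f$ against the topology of the surface. For $f\in\I_g$, the $2g$ invariant homology classes force a diagonal entry in that matrix, through the Lefschetz number. For a pure braid, a diagonal entry of a bounded power is found by comparing the number of punctures with the number of branches.

A similar conflict appears in our proof in the opposite direction, with a normal surface in place of the train track. The cells of a normal fiber carry a partially defined transition map that has \textit{no} periodic edge. Comparing the genus, or the number of punctures, with the number of exceptional edges gives a curve or an arc that this map must move. To treat an arbitrary normal subgroup, we also need the curve and its image to be in a simple position. The main new step, Proposition \ref{prop:spine}, places both in a graph whose complement is a disk.

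The count of non-parallel normal disks goes back to Kneser and Haken, and the product regions below form the parallelity bundle of \cite{Lac09}. Schleimer \cite{Sch03} used normal surfaces to show that a 3-manifold has only finitely many strongly irreducible fibrations. Our choice of spanning tree is modeled on Gaboriau's construction of independent generators for systems of isometries \cite{Gab97}.

\section{Background}

\subsection{Triangulations and normal surfaces}
Throughout, $\chi(S)<0$. When discussing $M_f$, we replace each puncture of $S$ by a boundary circle. Then $M_f$ is compact and irreducible, and its boundary is a possibly empty union of tori. A triangulation is a decomposition into tetrahedra with faces identified in pairs, and it need not be simplicial.

Consider the links $L$ in the interior of $M_f$ whose exterior $E$ is irreducible. The empty link is one of them. Let $t(f)$ be the least number of tetrahedra in a triangulation of such an exterior.

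The theorem of J{\o}rgensen and Thurston (see \cite{KR11} for a proof) provides a universal constant $C_0$ with the following property. After truncating the cusps of a finite volume orientable hyperbolic 3-manifold $M$ and drilling out some disjoint simple closed geodesics, one can triangulate the result with at most $C_0\vol(M)$ tetrahedra. No closed geodesic lies in a ball, so the drilled manifold is irreducible. Hence
\begin{equation}\label{eq:JT}
t(f)\leq C_0\vol(M_f)
\end{equation}
for pseudo-Anosov $f$. We also use the inequality of Kojima--McShane \cite{KM18},
\begin{equation}\label{eq:KM}
\vol(M_f)\leq 3\pi|\chi(S)|\log\lambda(f).
\end{equation}

A properly embedded surface is \textit{normal} if it meets each tetrahedron in standard triangles and quadrilaterals. In one tetrahedron, these disks form at most five parallel families: four of triangles and one of quadrilaterals. By Haken's theorem, a connected, two-sided, incompressible and boundary incompressible surface with $\chi<0$, in an irreducible and boundary irreducible 3-manifold, is isotopic to a normal surface \cite[Section 3.3]{Mat07}.

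\begin{lem}\label{lem:normal}
Let $L\subset M_f$ be a link with irreducible, triangulated exterior $E$. After an ambient isotopy, the fiber $S$ meets the neighborhood of $L$ in meridian disks, and $F=S\cap E$ is normal.
\end{lem}

\begin{proof}
Isotope $S$ to meet the neighborhood of $L$ in as few meridian disks as possible. Then $F$ is connected and $\chi(F)<0$. Suppose that $D$ is a compressing disk for $F$ in $E$. Since $S$ is incompressible, $\partial D$ bounds a disk $D'\subset S$, and $D'$ must contain a meridian disk. Since $M_f$ is irreducible, $(S\setminus D')\cup D$ is isotopic to $S$. This contradicts minimality, so $F$ is incompressible.

In particular $E$ is not a solid torus, and so it is boundary irreducible. In an irreducible manifold with torus boundary, a connected two-sided incompressible surface other than an annulus is boundary incompressible \cite[Lemma 1.10]{Hat}. Haken's theorem now applies, and the isotopy of $E$ extends to $M_f$.
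\end{proof}

\subsection{Well-suited curves and normal closures}
Let $T_a$ denote the Dehn twist about a curve $a$, and let $i(\cdot,\cdot)$ denote geometric intersection number. The next lemma is a form of the well-suited curve criterion of Lanier--Margalit \cite{LM22}.

\begin{lem}\label{lem:curves}
Let $g\geq3$ and $f\in\Mod(S_{g,n})$. Suppose that there are simple closed curves $a$ and $c$ with
$$i(a,c)=0\quad\text{and}\quad i(a,f(c))=1.$$
Then every Dehn twist about a nonseparating curve is a product of 24 conjugates of $f^{\pm1}$. In particular, the normal closure of $f$ contains $\PMod(S_{g,n})$.
\end{lem}

\begin{proof}
The element $w=T_{f(c)}T_c^{-1}=f\cdot T_cf^{-1}T_c^{-1}$ is a product of two conjugates of $f^{\pm1}$. The curve $w(a)=T_{f(c)}(a)$ meets $a$ once, and $T_{w(a)}T_a^{-1}=w\cdot T_aw^{-1}T_a^{-1}$ is a product of four conjugates. By change of coordinates, so is $T_xT_y^{-1}$ whenever $i(x,y)=1$. If $x$ and $y$ are disjoint nonseparating curves, then some curve meets each of them once, so $T_xT_y^{-1}$ is a product of eight conjugates.

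Since $g\geq3$, there is a lantern whose seven curves are nonseparating. Call its boundary curves $y_1,\dots,y_4$ and its interior curves $x_1,x_2,x_3$. The lantern relation gives
$$T_{y_4}=(T_{x_1}T_{y_1}^{-1})(T_{x_2}T_{y_2}^{-1})(T_{x_3}T_{y_3}^{-1}).$$
Twists about nonseparating curves are all conjugate, and they generate $\PMod(S_{g,n})$ \cite[Chapter 4]{FM12}.
\end{proof}

For braids we use arcs joining two distinct punctures, as in the work of Chen--Kordek--Margalit \cite{CKM19}.

\begin{lem}\label{lem:arcs}
Let $f\in\B_n$. Suppose that there are disjoint arcs $a$ and $c$ such that $a$ and an arc isotopic to $f(c)$ share one endpoint and are otherwise disjoint. Then the normal closure $N$ of $f$ contains $[\B_n,\B_n]$.
\end{lem}

\begin{proof}
Write $\sigma_a$ for the half twist about $a$. In $\B_n/N$ we have $\sigma_{f(c)}=\sigma_c$, so $\sigma_a$ commutes with $\sigma_{f(c)}$. These two elements also satisfy the braid relation, so they are equal in $\B_n/N$. By change of coordinates, any two consecutive Artin generators are equal in $\B_n/N$. Thus $\B_n/N$ is cyclic.
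\end{proof}

\section{The transition map of a normal fiber}\label{sec:transition}

Fix $f\in\Mod(S)$ and put $t=t(f)$. Choose an exterior $E$ triangulated with $t$ tetrahedra, and let $F=S\cap E$ be as in Lemma \ref{lem:normal}. Let $\widehat S$ be the closed surface obtained by capping off $\partial S$.

The surface $F$ is a finite cell complex. Its \textit{faces} are the normal disks, its \textit{edges} are the normal arcs, and its \textit{vertices} are its intersections with the 1-skeleton of $E$. An edge is \textit{interior} if it does not lie in $\partial F$.

\subsection{Forward and reversing faces}
In each parallel family of normal disks, exactly two sides of disks do not face another disk of the family. Count each such side with weight 3 or 4, according to the number of edges of its disk. The total weight is at most
$$2(4\cdot3+4)\,t=32t.$$
So one of the two sides of $F$ receives weight at most $16t$. Call it the \textit{positive} side. Since $f$ and $f^{-1}$ have the same normal closure, we may assume that it is the side into which the suspension flow points.

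A face is \textit{exposed} if its positive side does not face a disk of the same family. Let $\Theta$ be the set of edges of exposed faces. Then
\begin{equation}\label{eq:theta}
|\Theta|\leq16t.
\end{equation}
If a face $D$ is not exposed, let $s(D)$ be the adjacent parallel disk on its positive side. We call $D$ \textit{forward} if the region between $D$ and $s(D)$ lies on the negative side of $s(D)$, and \textit{reversing} otherwise. Let $X$ be the union of the closed forward faces, and $P$ the union of the closed reversing faces.

\begin{lem}\label{lem:transition}
The subcomplexes $X$ and $P$ are disjoint, and $s$ defines a cellular map $X\cup P\to F$ with the following properties.
\begin{enumerate}
\item The map $s|_X$ is an embedding, and it is homotopic to $f|_X$ as a map $(X,X\cap\partial S)\to(S,\partial S)$. A cell of $X$ lies on a given component of $\partial E$ if and only if its image does.
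\item The edges of $F$ can be totally ordered so that $s(e)$ is the immediate successor of $e$ for every edge $e$ of $X$.
\item The image of $H_1(P;\Q)$ in $H_1(\widehat S;\Q)$ is isotropic for the intersection form, and $P$ contains no component of $\partial S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ be a vertex of a face $D$ that is not exposed. The corresponding vertex $s(v)$ of $s(D)$ is found by leaving $v$ on the positive side and following the 1-skeleton of $E$ to the next point of $F$. The face $D$ is forward exactly when this segment arrives on the negative side. Neither statement depends on the choice of $D$. So $s(v)$ is well defined, and $X\cap P=\emptyset$. Likewise, for an edge $e$ of $D$, the edge $s(e)$ is the next parallel arc in the triangle of $E$ that contains $e$.

Choose product structures on the strips between $e$ and $s(e)$, and extend them over the regions between $D$ and $s(D)$. This defines $s$, together with a homotopy in $E$ from the inclusion of $X\cup P$ to $s$. Each track of the homotopy meets $S$ only at its endpoints, and it either lies in $\partial E$ or misses $\partial E$. Near the strips and the segments, the two sheets of $F$ are still parallel. Hence $s$ extends to a local homeomorphism on a neighborhood of $X\cup P$ in $F$. It preserves orientation near $X$ and reverses orientation near $P$.

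Cut $M_f$ along $S$ to get $S\times[0,1]$. The tracks starting on $X$ run from $S\times\{0\}$ to $S\times\{1\}$. Projecting them to $S$ shows that $s|_X$ is homotopic to $f|_X$ as a map of pairs. Each cell of $X$ is recovered from its image by moving to the next parallel cell on the negative side, so $s|_X$ is injective. This proves (1).

As long as the edges $e,s(e),s^2(e),\dots$ stay in $X$, they move in one direction through a finite family of parallel arcs in a triangle. So $s|_X$ has no periodic edge. As $s|_X$ is injective, the edges of $F$ are partitioned into maximal chains $e,s(e),\dots,s^k(e)$ with $k\geq0$ and with all but the last term in $X$. Listing these chains one after another proves (2).

The tracks starting on $P$ have both ends on $S\times\{0\}$. So $s|_P$ is homotopic to the inclusion as a map $(P,P\cap\partial S)\to(S,\partial S)$. For cycles $x,y$ in $P$, the algebraic intersection numbers therefore satisfy
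$$\hat\imath(x,y)=\hat\imath(s(x),s(y))=-\hat\imath(x,y),$$
and so they vanish. If $P$ contained a component of $\partial S$, then $s$ would map this circle to itself with degree 1. This is impossible, because $s$ reverses the boundary orientation. This proves (3).
\end{proof}

\subsection{An almost invariant graph}
The number of cells of $F$ is not bounded in terms of $t$. Nevertheless, we can cut $F$ into a disk in a way that respects $s$ except at $16t$ edges.

\begin{prop}\label{prop:spine}
There are subgraphs $\Lambda'\subset\Lambda$ of the 1-skeleton of $F$ with the following properties.
\begin{enumerate}
\item The graph $\Lambda$ contains $\partial F$, and $F\setminus\Lambda$ is an open disk.
\item The graph $\Lambda'$ is obtained from $\Lambda$ by deleting at most $16t$ open edges.
\item Every edge of $\Lambda'$ lies in $X$ or in $P$, and $s(\Lambda'\cap X)\subset\Lambda$.
\end{enumerate}
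\end{prop}

\begin{proof}
Let $\Gamma$ be the dual graph of $F$. Its vertices are the faces of $F$, and its edges are the interior edges of $F$, ordered as in Lemma \ref{lem:transition}(2). It is connected.

For a subgraph $\Delta\subset\Gamma$, let $T(\Delta)$ be the set of edges $e$ of $\Delta$ whose two ends are not joined by a path of edges of $\Delta$ smaller than $e$. Constant paths are allowed. This is the spanning forest of $\Delta$ given by the greedy algorithm. By definition,
\begin{equation}\label{eq:greedy}
e\in\Delta\setminus T(\Delta)\quad\Longrightarrow\quad e\notin T(\Gamma).
\end{equation}

Let $\Gamma_X$ be the subgraph induced on the forward faces, and put $T=T(\Gamma)$ and $T_X=T(\Gamma_X)$. The map $s$ embeds $\Gamma_X$ in $\Gamma$ and preserves the order of its edges. Hence $T(s(\Gamma_X))=s(T_X)$. Applying \eqref{eq:greedy} to both $\Gamma_X$ and $s(\Gamma_X)$, we get
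\begin{equation}\label{eq:both}
e\in\Gamma_X\setminus T_X\quad\Longrightarrow\quad e\notin T\ \text{ and }\ s(e)\notin T.
\end{equation}

Let $\Lambda$ be the 1-skeleton of $F$ with the open edges in $T$ removed. Its complement consists of the open faces glued along the spanning tree $T$, which proves (1). Let $\Lambda'$ be obtained from $\Lambda$ by also removing the open edges in $\Theta\cup T_X$.

Let $e$ be an edge of $\Lambda'$. It lies on no exposed face, so it lies in $X$ or in $P$. Suppose that it lies in $X$. If $e\subset\partial F$, then $s(e)\subset\partial F\subset\Lambda$. Otherwise the faces on both sides of $e$ are forward. Then $e\in\Gamma_X\setminus T_X$, and $s(e)\subset\Lambda$ by \eqref{eq:both}. This proves (3).

For (2), we claim that
$$|T_X\setminus T|\leq|\Theta\cap T|.$$
Consider the forest $T\cap\Gamma_X$, with all forward faces as its vertices, and let $k$ be the number of its components. By \eqref{eq:both} it is contained in the forest $T_X$, so $|T_X\setminus T|\leq k$. Not every face is forward, since the last edge in our order does not lie in $X$. As $T$ is connected, each of the $k$ components is therefore joined by an edge of $T$ to a face that is not forward. That face is exposed because $X\cap P=\emptyset$, so the edge lies in $\Theta\cap T$. Such an edge has only one forward end, so different components give different edges. This proves the claim.

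By the claim and \eqref{eq:theta}, the number of edges removed from $\Lambda$ is at most
\[
|\Theta\setminus T|+|T_X\setminus T|\leq|\Theta|\leq16t.\qedhere
\]
\end{proof}

\section{Lower bound for mapping class groups}

The following statement holds for mapping classes of every Nielsen--Thurston type.

\begin{thm}\label{thm:lower}
Let $f\in\Mod(S_{g,n})$ and suppose that $g>16\,t(f)$. Then every Dehn twist about a nonseparating curve is a product of 24 conjugates of $f^{\pm1}$, and the normal closure of $f$ contains $\PMod(S_{g,n})$.
\end{thm}

\begin{proof}
We keep the notation of Section \ref{sec:transition} and use rational coefficients. Since $F\setminus\Lambda$ is a disk, $H_1(\Lambda)$ surjects onto $H_1(\widehat S)$. Deleting an edge lowers the first Betti number of a graph by at most one. So the image of
$$H_1(\Lambda')=H_1(\Lambda'\cap X)\oplus H_1(\Lambda'\cap P)$$
in $H_1(\widehat S)$ has dimension at least $2g-16t>g$. By Lemma \ref{lem:transition}(3), the image of the second summand has dimension at most $g$. Hence $\Lambda'\cap X$ contains an embedded cycle $c$ that is nonzero in $H_1(\widehat S)$.

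The image $s(c)$ is an embedded cycle homotopic to $f(c)$. By Proposition \ref{prop:spine}(3), both $c$ and $s(c)$ lie in $\Lambda$.

Each component of $\partial F$ bounds a disk in $\widehat S$, so $c$ contains an interior edge. Let $e$ be the largest one. Then $s(e)$ is an interior edge of $s(c)$. It is larger than $e$, so it is not an edge of $c$.

Join the two sides of the midpoint of $s(e)$ by an embedded arc in the disk $F\setminus\Lambda$. This gives a simple closed curve $a$ that meets $\Lambda$ only at that midpoint. It misses $c$ and crosses $s(c)$ exactly once. Thus $i(a,c)=0$ and $i(a,f(c))=1$. Since $g>16$, Lemma \ref{lem:curves} applies.
\end{proof}

If $H$ is a proper normal subgroup of $\Mod(S_g)$ and $f\in H$, then Theorem \ref{thm:lower} gives $t(f)\geq g/16$. By \eqref{eq:JT},
\begin{equation}\label{eq:lower}
V(H)\geq\frac{g}{16C_0}.
\end{equation}

\section{Upper bound for mapping class groups}

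For each $g\geq2$, Farb--Leininger--Margalit \cite[Theorem 1.1]{FLM08} found a pseudo-Anosov $f_g\in\I_g$ with $\log\lambda(f_g)<4.127$. By \eqref{eq:KM},
$$V(\I_g)\leq 3\pi(2g-2)\cdot4.127<78(g-1).$$
Together with \eqref{eq:lower}, this proves Theorem \ref{thm:volume}.

The same examples give a sharp statement for the translation length $\ell_{WP}(f)$ of $f$ in the Weil--Petersson metric on Teichm\"uller space.

\begin{cor}\label{cor:WP}
For $g\geq3$, the infimum of $\ell_{WP}(f)$ over the pseudo-Anosov elements of proper normal subgroups of $\Mod(S_g)$ is $\asymp\sqrt g$.
\end{cor}

\begin{proof}
There are universal constants $C_1$ and $C_2$ such that
$$\vol(M_f)\leq C_1\sqrt g\,\ell_{WP}(f)\quad\text{and}\quad\ell_{WP}(f)\leq C_2\sqrt g\,\log\lambda(f).$$
These are theorems of Brock--Bromberg \cite{BB16} and Linch \cite{Lin74}, respectively. Combine the first with \eqref{eq:lower}, and apply the second to $f_g$.
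\end{proof}

\section{Lower bound for braid groups}

When $S=D_n$, the surface $\widehat S$ is a sphere and the homological count gives nothing. As in the treatment of pure braids in \cite{BS20}, we apply the pigeonhole principle to the punctures instead.

\begin{thm}\label{thm:lowerbraid}
Let $f\in\B_n$ and suppose that $n>37\,t(f)$. Then the normal closure of $f$ contains $[\B_n,\B_n]$.
\end{thm}

\begin{proof}
We keep the notation of Section \ref{sec:transition}. Call the $n$ inner components of $\partial S$ the \textit{puncture circles}. A puncture circle is \textit{good} if it lies in $\Lambda'$ and is not preserved by $f^2$.

At most $16t$ puncture circles fail to lie in $\Lambda'$. Each torus of $\partial E$ contains at least two triangles, so $\partial E$ has at most $2t$ components. Each orbit of punctures accounts for one of them, so $f^2$ fixes at most $4t$ punctures. Hence the number of good circles is at least
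$$n-20t>16t+1.$$

The graph $\Lambda$ is connected, so $\Lambda'$ has at most $16t+1$ components. Some component $K$ of $\Lambda'$ therefore contains two good circles. Let $\delta$ be one of them. Since $X$ and $P$ are disjoint, $K$ lies in one of the two. By Lemma \ref{lem:transition}(3), it lies in $X$.

Let $c$ be a shortest edge path in $K$ from $\delta$ to the union of the other puncture circles. It is embedded, and it meets the puncture circles only at its endpoints. By Lemma \ref{lem:transition}(1), the same holds for $s(c)$. Both paths lie in $\Lambda$.

Since $f^2(\delta)\neq\delta$, the map $f$ does not preserve the pair of circles joined by $c$. So $s(c)$ has an endpoint on a puncture circle $\delta'$ that is disjoint from $c$. Choose a puncture circle $\delta''$ disjoint from $c\cup s(c)$. Join the midpoint of an edge of $\delta'$ to the midpoint of an edge of $\delta''$ by an embedded arc $a$ through the disk $F\setminus\Lambda$.

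Now collapse each puncture circle to a puncture, and push $c$ and $s(c)$ slightly off the outer boundary. Then $a$ is disjoint from $c$, and it meets $s(c)$ only in one common endpoint. The arc $s(c)$ is homotopic, and hence isotopic, to $f(c)$. Lemma \ref{lem:arcs} applies.
\end{proof}

By \eqref{eq:JT}, every normal subgroup $H$ of $\B_n$ that does not contain $[\B_n,\B_n]$ satisfies
\begin{equation}\label{eq:lowerbraid}
V(H)\geq\frac{n}{37C_0}.
\end{equation}

\section{Upper bound for braid groups}

Let $n\geq4$. The pure braid group $\PB_n$ is normal in $\B_n$ and has non-abelian quotient. We use the chain of curves from \cite[Section 6]{BS20}, in which $a_i$ surrounds the $i$th and $(i+1)$st punctures for $1\leq i\leq n-1$. Put
$$h_n=\prod_{i\text{ odd}}T_{a_i}\prod_{i\text{ even}}T_{a_i}^{-1}\in\PB_n.$$

Let $Q$ be the matrix of intersection numbers between the odd and the even curves. The curves fill $D_n$. By Thurston's construction \cite[Section 14.1]{FM12}, the braid $h_n$ is pseudo-Anosov and
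$$\lambda(h_n)+\lambda(h_n)^{-1}=2+\mu,$$
where $\mu$ is the largest eigenvalue of $QQ^{T}$. The row and column sums of $Q$ are at most 4, so $\mu\leq16$. By \eqref{eq:KM},
$$V(\PB_n)\leq3\pi(n-1)\log18<28(n-1).$$
Together with \eqref{eq:lowerbraid}, this proves Theorem \ref{thm:braid}.

\section{Fibered cones}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Taking $L$ to be empty gives $t(f)\leq t$. So the first assertion is the case $n=0$ of Theorem \ref{thm:lower}.

Now let $M$ be closed and hyperbolic, and fix a triangulation with $t$ tetrahedra. A primitive integral class in a fibered cone has a connected fiber $S_g$, and its Thurston norm is $2g-2$ \cite{Thu86}. If its monodromy is not a normal generator, then $g\leq16t$, so the class has norm at most $32t-2$. The Thurston norm of a hyperbolic manifold is nondegenerate. Hence there are only finitely many such classes in all the fibered cones of $M$ together.
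\end{proof}

A triangulation of $M_f$ lifts to the $k$-fold cover $M_{f^k}$. So in Theorem \ref{thm:cone}, every power $f^k$ with $1\leq k<g/(16t)$ is also a normal generator. Theorems \ref{thm:lower} and \ref{thm:lowerbraid} apply to cusped manifolds as well.

\begin{cor}
Let $M$ be an orientable hyperbolic 3-manifold of finite volume.
\begin{enumerate}
\item If $M=M_f$ with $f\in\Mod(S_{g,n})$ and $g>16C_0\vol(M)$, then the normal closure of $f$ contains $\PMod(S_{g,n})$.
\item If $M=M_f$ with $f\in\B_n$ and $n>37C_0\vol(M)$, then the normal closure of $f$ consists of the braids whose exponent sum is a multiple of that of $f$.
\end{enumerate}
\end{cor}

\begin{proof}
Combine the two theorems with \eqref{eq:JT}. For (2), recall that $[\B_n,\B_n]$ is the kernel of the exponent sum.
\end{proof}

\subsection*{Remark}
The orders of growth in Theorems \ref{thm:volume} and \ref{thm:braid} are sharp, but we have not tried to optimize the constants 16 and 37. Our proof needs a triangulation. We do not know whether a mapping class must be a normal generator when the Heegaard genus of $M_f$, or the rank of $\pi_1(M_f)$, is small compared with $g$.

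\end{document}
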